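\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\kk{\mathbf{k}}
\def\Oc{\mathcal{O}}
\def\Hc{\mathcal{H}}
\def\Mc{\mathcal{M}}
\def\Nc{\mathcal{N}}
\def\Sc{\mathcal{S}}
\def\del{\partial}
\def\rk{\operatorname{rk}}
\def\pf{\noindent{\sl Proof:} }

\title{Complete families of exact complexes\\ and a rule of signs for torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the dimension of complete subvarieties in weighted projectivizations of the variety of exact complexes. As a consequence, if a torus of rank $r$ acts almost freely on a finite complex $X$, and the sequence $(-1)^ib_i(X)$ changes sign $s$ times, then the total rational Betti number of $X$ is at least $\exp(r^2/175s)$. The exponential growth predicted by Halperin's toral rank conjecture therefore holds when $s=O(r)$, whatever the dimension of $X$. We also prove a local version, which needs few sign changes in only one window of degrees, and the analogous bound for free complexes over graded rings of any characteristic.
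\end{abstract}

\tableofcontents

\addtocounter{section}{-1}

\section{Introduction}

\noindent{\bf A. Background and motivation.}
Let $V^\bullet$ be a graded vector space which admits an exact differential. The exact differentials form an open stratum in the projectivized Buchsbaum--Eisenbud variety $\PP C(V^\bullet)$. Kapranov and Routis \cite{KR} compactified this stratum by a normal crossings divisor whose points are spectral sequences. Their theorem tells us how an exact complex can degenerate. Here we ask when it is forced to: how large can a \emph{complete} family of exact complexes be?

Once the matrix entries are allowed to scale with different weights, this becomes a well-known problem. Let $F$ be a graded free complex of total rank $n$ over a graded ring $R$ of dimension $d$, with nonzero homology of finite length. Then $F$ is a family of exact complexes over $\operatorname{Proj}R$, and one expects $n$ to be exponentially large in $d$. The topological form of this expectation is Halperin's toral rank conjecture \cite{Halperin}: if a torus of rank $r$ acts with finite stabilizers on a finite complex $X$, then $\dim H^\bullet(X,\QQ)\geq 2^r$.

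For resolutions over a polynomial ring, the bound $n\geq 2^d$ was proved by Walker \cite{Walker}, and in characteristic $2$ by VandeBogert and Walker \cite{VW}. In characteristic $2$, VandeBogert \cite{V} has extended it to arbitrary complexes and to differential modules with a free flag. In characteristic $0$ the bound $2^d$ fails for complexes, by the examples of Iyengar and Walker \cite{IW}. The published unconditional bounds for torus actions that we know of are linear in $r$, see \cite{AP, Amann, Zoller}.

A second line of results bounds the number of steps in $F$ rather than its rank. By work of Carlsson, Allday--Puppe and Avramov--Buchweitz--Iyengar \cite{Carlsson, AP, ABI}, a free flag in $F$ has length at least $d$. In this paper we link the two quantities. We show that the rank is exponential unless every flag compatible with the degrees is much longer than $d$.

\vskip .2cm

\noindent{\bf B. Summary of results.}
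Let $T=(S^1)^r$, $r\geq1$, and let $X$ be a nonempty finite $T$-CW complex with finite stabilizers. For example, $X$ can be a compact manifold with a smooth almost free action. Put $b_i=\dim H^i(X,\QQ)$ and $b(X)=\sum b_i$. As in Descartes' rule, zeros are ignored when we count sign changes.

\begin{thm}\label{thm:torus}
If the sequence $b_0,-b_1,b_2,-b_3,\dots$ changes sign $s$ times, then
\[
s\cdot\log b(X)\ \geq\ \frac{r^2}{175}.
\]
\end{thm}

In particular, if $X$ has at most $Cr$ nonzero Betti numbers, then $b(X)\geq e^{r/(175C)}$. The degrees in which they occur are arbitrary. For $X=(S^{2a-1})^r$ we have $s=r$ and $b(X)=2^r$, so the order $r^2$ cannot be improved.

The next result allows any number of sign changes outside a single window.

\begin{thm}\label{thm:torus-local}
Let $N$ be the largest degree with $b_N\neq0$. Let $0\leq u<v\leq N$ be integers such that $\sum_{i\leq j}(-1)^ib_i\neq 0$ for $u\leq j<v$. Put $\theta=(v-u)/N$, and let $s_0\geq1$ bound the number of sign changes in $((-1)^ib_i)_{u\leq i\leq v}$. Then
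\[
\log b(X)\ \geq\ \min\Bigl(\frac{\theta\,(r-1)^2}{90\,s_0},\ \frac{\sqrt\theta\,(r-1)}{13}\Bigr).
\]
\end{thm}

Thus, in a sequence of actions with $\log b(X)=o(r)$, \emph{every} such window of fixed relative length must contain a number of sign changes superlinear in $r$.

The algebraic counterpart needs no assumption on the characteristic or on the singularities of the ring. Following \cite{HS}, call a graded free complex $F$ \emph{quasi-pure} if, for $i<j$, the degree of each generator of $F_i$ is at most the degree of each generator of $F_j$.

\begin{thm}\label{thm:algebra}
Let $R=\bigoplus_{i\geq0}R_i$ be a finitely generated commutative algebra of dimension $d\geq1$ over a field $R_0=\kk$. Let $F\neq0$ be a finite minimal complex of graded free $R$-modules with homology of finite length. Suppose that either
\begin{enumerate}
\item[(a)] the generators of $F$ lie in $s+1$ distinct degrees, or
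\item[(b)] $F$ is quasi-pure and has $s+1$ nonzero terms.
\end{enumerate}
Then $s\cdot\log\bigl(\sum_i\rk F_i\bigr)\geq d^2/175$.
\end{thm}

These statements are deduced from Theorems \ref{thm:main} and \ref{thm:local}, which concern complete families over arbitrary projective schemes.

\vskip .2cm

\noindent{\bf C. Phenomena behind the results.}
We test complexes against the supernatural bundles of Eisenbud and Schreyer \cite{ES}. The pairing of such bundles with general complexes was developed by Eisenbud and Erman \cite{EE}, and Zoller \cite{Zoller} brought Boij--S\"oderberg theory to the toral rank problem.

The inequalities of that theory are linear in the Betti numbers, and by themselves they cannot prove Theorem \ref{thm:algebra}, even for $s=d$. Indeed, take a pure resolution whose degrees are the integers nearest to $W\sin^2(\pi i/2d)$, $0\leq i\leq d$. As $W\to\infty$, the Herzog--K\"uhl formula shows that its Betti numbers become proportional to $(1,2,\dots,2,1)$. Walker's proof is nonlinear. It depends, however, on the Euler characteristic of the homology, which may vanish for a complex that is not a resolution.

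Our main tool is a \emph{quadratic} inequality, Proposition \ref{prop:key}, in which no Euler characteristic appears. Cut $F$ at some degree, and let $G$ be the subcomplex below the cut. The inclusion $G\to F$ is locally null-homotopic. If the obstructions to simplifying the local homotopies all vanished, then the identity of $G$ would be homotopic to a nilpotent operator. So there must be many obstructions. They are indexed by pairs of generators on opposite sides of the cut.

The advantage is that we may choose the cut. A covering argument finds one near which the steps of the flag do not accumulate. In the example above it lies in the middle of the resolution. For such a cut, a modified Chebyshev polynomial produces a test bundle with exponentially more sections than any one pair of generators can obstruct.

\vskip .2cm

\noindent{\bf D. Future directions.}
We do not prove Halperin's conjecture, nor an exponential bound without a hypothesis on the sign changes. For the latter, one would have to treat complexes in which long chains of short differentials cross every cut. We have made no effort to optimize the constants.


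\section{Weighted families of complexes}\label{sec:families}

Let $\kk$ be a field, $Y$ a projective $\kk$-scheme, and $L$ an ample line bundle on $Y$. We put $\dim\emptyset=-1$.

\begin{Defi}\label{def:family}
A \emph{weighted family} of rank $n\geq1$ on $(Y,L)$ consists of:
\begin{enumerate}
\item[(1)] integers $a_1\leq\dots\leq a_n$, the \emph{weights}, and an integer $\sigma\geq0$;
\item[(2)] integers $t_1\leq\dots\leq t_n$, the \emph{levels}, with $t_{i+1}-t_i\in\{0,1\}$;
\item[(3)] an $n\times n$ matrix $D$ with $D_{ij}\in H^0(Y,L^{a_j-a_i+\sigma})$ and $D^2=0$, such that $D_{ij}=0$ unless $t_i<t_j$ and $a_j-a_i+\sigma>0$.
\end{enumerate}
Its \emph{length} is $s=t_n-t_1$, and its \emph{width} is $W=a_n-a_1+s\sigma$.
\end{Defi}

We denote a family simply by $D$. Trivializing $L$ at a point $y\in Y$ gives a square-zero operator $D(y)$ on $\kk(y)^n$, whose rank does not depend on the trivialization. We say that $D$ is \emph{exact at $y$} if $D(y)$ has no homology, that is, if $\rk D(y)=n/2$. This is an open condition. We say that $D$ is \emph{exact} if it is exact at every point. An exact family on a nonempty $Y$ has $n\geq2$, $s\geq1$ and $W>0$.

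For example, let $Y$ be a closed subvariety of $\PP C(V^\bullet)$ and $L=\Oc(1)$. The universal differential is a weighted family with $\sigma=0$, in which a basis of $V^i$ has weight $-i$. Other weights correspond to weighted projectivizations. Torus actions will give families with $\sigma=1$.

\vskip .2cm

A \emph{cut} is an integer $p$ with $1\leq p<n$. It gives a block decomposition
\begin{equation}\label{eq:block}
D=\begin{pmatrix}D'&C\\0&D''\end{pmatrix},
\end{equation}
where $D'$ has size $p\times p$. Both $D'$ and $D''$ are weighted families, and the sum of their lengths is at most $s$. If $D$ and $D'$ are exact at a point, then so is $D''$. We denote by $Z_p\subset Y$ the closed set where $D'$ is not exact.

\begin{Defi}
A \emph{crossing} of the cut $p$ is a triple of integers $(b,c,j)$ with
\[
1\leq c\leq p<b\leq n,\qquad 1\leq j\leq t_b-t_c .
\]
Its \emph{width} is $w_{bcj}=a_b-a_c+j\sigma$.
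\end{Defi}

Every crossing has width at most $W$. Since $s<n$, a cut has at most $n^3/4$ crossings.


\section{The identity operator of a subcomplex}\label{sec:key}

\begin{prop}\label{prop:key}
Let $Y$ be integral, let $D$ be an exact family on $(Y,L)$, and let $p$ be a cut with $Z_p=Y$. Then for every line bundle $E$ on $Y$,
\[
h^0(Y,E)\ \leq\ \sum_{(b,c,j)}h^{j-1}\bigl(Y,\,E\otimes L^{-w_{bcj}}\bigr),
\]
where the sum is over the crossings of $p$.
\end{prop}

\pf The proof has three steps.

\vskip .2cm

\noindent\textbf{Step 1: coherent systems of homotopies.}
For $j\in\ZZ$, let $\Hc_j$ be the sheaf of $n\times p$ matrices whose $(b,c)$ entry is a section of $E\otimes L^{a_c-a_b-j\sigma}$. Define
\[
\del:\Hc_j\to\Hc_{j-1},\qquad \del\Phi=D\Phi-(-1)^j\,\Phi D'.
\]
Then $\del^2=0$. As $Y$ is reduced and $D$ has constant rank $n/2$, the kernel and image of $D$ are equal subbundles in any local trivialization of $L$. So locally there is a matrix $h$ with $Dh+hD=1$, and $\Phi\mapsto h\Phi$ contracts $\Hc_\bullet$. Hence $\Hc_\bullet$ is an exact complex of coherent sheaves, and its sections over an affine open set form an exact complex.

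Fix a finite affine covering of $Y$. Let $\check C^\bullet$ denote the \v Cech cochains, and let $\delta$ be the \v Cech differential, which commutes with $\del$. Let $\iota$ be the $n\times p$ matrix of the inclusion of the first $p$ coordinates, so that $D\iota=\iota D'$. Let $\Sc$ be the vector space of sequences $(e,y_1,y_2,\dots)$ with $e\in H^0(Y,E)$, $y_j\in\check C^{j-1}(\Hc_j)$ and
\begin{equation}\label{eq:system}
\del y_1=e\,\iota,\qquad \del y_{j+1}=\delta y_j\quad(j\geq1).
\end{equation}
Given $e$, these equations can be solved one after another, because each right-hand side is a $\del$-cycle. Thus the projection $\Sc\to H^0(Y,E)$ is surjective.

\vskip .2cm

\noindent\textbf{Step 2: removing the entries at the crossings.}
Call $t_b-t_c$ the \emph{span} of the matrix position $(b,c)$, and call the position \emph{outer} if $b>p$. By Definition \ref{def:family}(3), an entry of $\del\Phi$ involves only entries of $\Phi$ of strictly larger span. An outer entry of $\del\Phi$ involves only outer entries of $\Phi$.

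For $0\leq\tau\leq s$, let $\Sc_\tau\subset\Sc$ be the subspace defined by
\[
(y_j)_{bc}=0\quad\text{for all crossings $(b,c,j)$ with } t_b-t_c>\tau .
\]
Let $N_\tau$ be its image in $H^0(Y,E)$. Then $N_0\subset\dots\subset N_s=H^0(Y,E)$.

Let $\tau\geq1$, let $(e,y)\in\Sc_\tau$, and let $(b,c,j)$ be a crossing of span $\tau$. We have $\delta(y_j)_{bc}=(\del y_{j+1})_{bc}$. The right-hand side involves only outer entries of $y_{j+1}$ of span at least $\tau+1\geq j+1$, and these vanish. So $(y_j)_{bc}$ is a cocycle. Taking cohomology classes gives a linear map
\[
o_\tau:\ \Sc_\tau\longrightarrow\bigoplus_{(b,c,j):\ t_b-t_c=\tau}H^{j-1}\bigl(Y,E\otimes L^{-w_{bcj}}\bigr).
\]

Suppose $o_\tau(e,y)=0$. Then the outer entries of $y_1$ of span $\tau$ vanish. For $2\leq j\leq\tau$, choose $\xi_j\in\check C^{j-2}(\Hc_j)$, supported in the outer positions of span $\tau$, such that $\delta\xi_j$ agrees with $y_j$ in those positions. Put $\xi_j=0$ for all other $j$, and
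\[
y'_j=y_j-\delta\xi_j-\del\xi_{j+1}.
\]
Then $(e,y')$ satisfies \eqref{eq:system}. Since $\del\xi_{j+1}$ has no entries of span $\geq\tau$, we get $(e,y')\in\Sc_{\tau-1}$, and so $e\in N_{\tau-1}$. Therefore $\dim N_\tau/N_{\tau-1}\leq\rk o_\tau$. Summing over $\tau$, we see that the proposition will follow once we show that $N_0=0$.

\vskip .2cm

\noindent\textbf{Step 3: nilpotence.}
Let $(e,y)\in\Sc_0$. Take the component of $y_1$ on one nonempty open set of the covering, restrict it to the generic point of $Y$, and trivialize $E$ and $L$ there. Write this matrix as $\binom AB$, with $A$ of size $p\times p$. In the notation of \eqref{eq:block}, the upper block of the equation $\del y_1=e\iota$ reads
\[
D'A+AD'+CB=e\cdot\mathrm{Id}.
\]
Hence $CB$ commutes with $D'$ and acts on the homology of $D'$ as the scalar $e\in\kk(Y)$. This homology is nonzero, since $Z_p=Y$.

By the definition of $\Sc_0$, we have $B_{bc}=0$ unless $t_b\leq t_c$. Also $C_{c'b}=0$ unless $t_{c'}<t_b$. So $(CB)_{c'c}=0$ unless $t_{c'}<t_c$, and $CB$ is nilpotent. It follows that $e=0$. \qed


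\section{Test bundles}\label{sec:tests}

\paragraph{A. The numerical inequality.}
Let $z_1,\dots,z_m$ be positive real numbers. For real $w$ and $i\geq0$, put
\[
\gamma_i(w)=
\begin{cases}
\prod_{l=1}^m|z_l-w|&\text{if exactly $i$ of the $z_l$ are less than $w$,}\\
0&\text{otherwise.}
\end{cases}
\]
This function is continuous in $(z_1,\dots,z_m)$. It is the cohomology table of a supernatural sheaf \cite{ES}. We realize it asymptotically on any projective variety by means of Frobenius, in the spirit of Iyengar, Ma and Walker \cite{IMW}.

\begin{prop}\label{prop:numerical}
Let $D$ be an exact family, and let $p$ be a cut with $\dim Z_p\geq m\geq1$. Then for all $z_1,\dots,z_m>0$,
\begin{equation}\label{eq:numerical}
z_1\cdots z_m\ \leq\ \sum_{(b,c,j)}\gamma_{j-1}(w_{bcj}).
\end{equation}
\end{prop}

\pf We begin with some reductions. By continuity we may assume that all $z_l$ are rational, with common denominator $\mu$. Replace $Y$ by an $m$-dimensional integral closed subscheme of $Z_p$. The hypotheses now say that the minors of $D$ of size $n/2$ have no common zero, and that the minors of $D'$ of size $\geq p/2$ vanish identically.

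If $\kk$ has characteristic $0$, spread $Y$, $L$, $D$ and these identities out over a finitely generated subring of $\kk$. Over a dense open subset of its spectrum, the fibers have dimension $m$, the bundle $L$ is ample, and $D$ is exact. Pass to a closed point of this open set. Since \eqref{eq:numerical} involves only the weights and levels, we may thus assume that $\kk$ has characteristic $\ell>0$. Extending the field and passing to a component, we may also assume that $\kk$ is algebraically closed and $Y$ is integral.

For some $\nu>0$ there is a finite surjective morphism $Y\to\PP^m$ which pulls $\Oc(1)$ back to $L^\nu$. Let $P=(\PP^1)^m$. The finite morphism $P\to\operatorname{Sym}^m\PP^1=\PP^m$ pulls $\Oc(1)$ back to $\Oc(1,\dots,1)$. Replace $Y$ by an $m$-dimensional irreducible component of $Y\times_{\PP^m}P$, with its reduced structure. We then have a finite surjective morphism
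\[
g:Y\to P,\qquad g^*\Oc(1,\dots,1)=L^\nu .
\]

We use the standard estimate $h^i(\Nc\otimes M^u)=O(u^{\dim\operatorname{Supp}\Nc})$, valid for any coherent sheaf $\Nc$ and any line bundle $M$ on a projective scheme \cite[Example 1.2.33]{Laz}. Let $\Mc$ be a coherent sheaf of generic rank $\rho$ on $P$. A sum of $\rho$ copies of a sufficiently negative line bundle embeds with torsion cokernel in both $\Mc$ and $\Oc_P^{\oplus\rho}$. Hence
\begin{equation}\label{eq:asymptotic}
h^i(P,\Mc\otimes M^u)=\rho\,h^i(P,M^u)+O(u^{m-1}).
\end{equation}

Now let $q$ be a power of $\ell$. Raising all entries of $D$ to the power $q$ gives a weighted family on $(Y,L^q)$ with the same weights and levels. This operation does not change the rank of $D$ or of $D'$ at any point. Write $q=\mu\nu u+q_0$ with $0\leq q_0<\mu\nu$, and apply Proposition \ref{prop:key} to the new family and to
\[
E=g^*\Oc(u\mu z_1,\dots,u\mu z_m).
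\]
For a fixed integer $w$ we have
\[
g_*(E\otimes L^{-qw})=g_*(L^{-q_0w})\otimes\Oc\bigl(u\mu(z_1-w),\dots,u\mu(z_m-w)\bigr).
\]
Only finitely many sheaves $g_*(L^{-q_0w})$ occur as $q$ varies, and each has generic rank $\deg g$. By \eqref{eq:asymptotic} and the K\"unneth formula,
\[
h^i(Y,E\otimes L^{-qw})=\deg g\cdot(u\mu)^m\,\gamma_i(w)+O(u^{m-1}).
\]
Since $\gamma_0(0)=z_1\cdots z_m$, we obtain \eqref{eq:numerical} by letting $q\to\infty$. \qed

\begin{cor}\label{cor:length}
In the situation of Proposition \ref{prop:numerical}, suppose that for some $\kappa>0$ all crossings satisfy $w_{bcj}\geq\kappa j$. Then $m<s$.
\end{cor}

\pf Observe that
\begin{equation}\label{eq:vanish}
\gamma_{j-1}(w)=0\quad\text{if } j\leq m\text{ and } z_1,\dots,z_j\leq w.
\end{equation}
Indeed, either $w$ equals one of $z_1,\dots,z_j$, or at least $j$ of the $z_l$ are less than $w$. Take $z_l=\kappa l$. Then all terms of \eqref{eq:numerical} with $j\leq m$ vanish. So there is a crossing with $j>m$, and $j\leq s$. \qed

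\paragraph{B. Chebyshev nodes.}
We now choose the $z_l$ so that each term on the right of \eqref{eq:numerical} is exponentially smaller than the left-hand side.

\begin{prop}\label{prop:chebyshev}
Let $D$ be an exact family of rank $n$ and width $W$, and let $p$ be a cut with $\dim Z_p\geq m$. Let $k$ be an integer with $1\leq k\leq m$, and let $\kappa\geq\pi^2kW/(4m^2)$. Suppose that
\[
w_{bcj}\ \geq\ \kappa\cdot\min(j,k)\quad\text{for all crossings }(b,c,j).
\]
Then $n^3\geq4e^k$.
\end{prop}

\pf Let $T_m$ be the Chebyshev polynomial, $T_m(\cos\phi)=\cos m\phi$. The roots of $T_m(1-2x/W)$ are
\[
x_l=W\sin^2\frac{(2l-1)\pi}{4m},\qquad l=1,\dots,m.
\]
Since $|T_m|\leq1=T_m(1)$ on $[-1,1]$, we have
\begin{equation}\label{eq:cheb}
\prod_l|x_l-w|\ \leq\ \prod_lx_l\qquad\text{for } 0\leq w\leq W.
\end{equation}
The inequality $\sin\phi\leq\phi$ gives $x_l\leq\kappa(l-\frac12)^2/k$. In particular, $x_l<\kappa l$ for $l\leq k$. Put
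\[
z_l=\kappa l\quad(l\leq k),\qquad z_l=x_l\quad(l>k).
\]

By \eqref{eq:vanish}, the terms of \eqref{eq:numerical} with $j\leq k$ vanish. For $j>k$, the width $w=w_{bcj}$ lies in $[\kappa k,W]$, so $|z_l-w|\leq|x_l-w|$ for all $l$. By \eqref{eq:cheb}, such a term is at most $\prod x_l$. There are at most $n^3/4$ terms, and therefore
\[
\frac{n^3}4\ \geq\ \prod_{l=1}^k\frac{z_l}{x_l}\ \geq\ \prod_{l=1}^k\frac{kl}{(l-\frac12)^2}
\ =\ \frac{k^k}{k!}\prod_{l=1}^k\Bigl(\frac{2l}{2l-1}\Bigr)^2 .
\]
The last product is at least $\prod_{l\leq k}\frac{2l+1}{2l-1}=2k+1$. As $k!\leq e\sqrt k\,(k/e)^k$ and $2k+1\geq e\sqrt k$, the right-hand side is at least $e^k$. \qed


\section{The dimension of a complete family}\label{sec:main}

\paragraph{A. Main results.}

\begin{thm}\label{thm:main}
Let $D$ be an exact weighted family of rank $n$ and length $s$ on a projective scheme $Y$. Then
\[
(\dim Y+1)^2\ \leq\ 175\,s\log n .
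\]
\end{thm}

For $a_1<x<a_n$, let $p(x)$ be the number of weights $a_i\leq x$. It is a cut.

\begin{thm}\label{thm:local}
Let $D$ be an exact weighted family of rank $n$ and width $W$. Let $a_1\leq u<v\leq a_n$, and put $\vartheta=(v-u)/W$. Suppose that:
\begin{enumerate}
\item[(1)] $\dim Z_{p(x)}\geq m\geq1$ for all $x\in(u,v)$;
\item[(2)] there are at most $s_0$ indices $i$ with $t_i<t_{i+1}$ and $a_i,a_{i+1}\in[u,v]$, where $s_0\geq1$.
\end{enumerate}
Then
\[
3\log n\ \geq\ \min\Bigl(\frac{\vartheta m^2}{15\,s_0},\ \frac{\sqrt\vartheta\,m}{3}\Bigr).
\]
\end{thm}

\paragraph{B. Choosing the cut.}
We use the following form of the Hardy--Littlewood maximal inequality.

\begin{lem}\label{lem:cover}
Let $\Sigma$ be a collection of at most $s$ real numbers, counted with multiplicity. Let $\kappa>0$, and let $J$ be a compact interval of length $|J|\geq2\kappa s$. Then there is $x\in J$ such that $|I|\geq\kappa\cdot\#(\Sigma\cap I)$ for every closed interval $I$ containing $x$.
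\end{lem}

\pf Suppose not. Enlarging the offending intervals slightly, we can cover $J$ by open intervals $I$ with $|I|<\kappa\cdot\#(\Sigma\cap I)$. In a minimal finite subcover, no real number lies in three of the intervals. Summing over this subcover gives $|J|<2\kappa s$, a contradiction. \qed

\begin{prop}\label{prop:cut}
An exact family of rank $n$ and length $s$ on a nonempty $Y$ has a cut $p$ with
\[
(\dim Z_p+1)^2\ \leq\ 15\,s\log n .
\]
\end{prop}

\pf Put $\kappa_0=(a_n-a_1)/(2s)$. We first find a cut $p$ with
\begin{equation}\label{eq:goodcut}
a_b-a_c\ \geq\ \kappa_0\,(t_b-t_c)\qquad\text{for } c\leq p<b.
\end{equation}
If $\kappa_0=0$, any cut will do. Otherwise, let $\Sigma$ consist of the $s$ numbers $a_i$ for which $t_i<t_{i+1}$. Then $t_b-t_c\leq\#(\Sigma\cap[a_c,a_b])$ for $c<b$. Apply Lemma \ref{lem:cover} with $J=[a_1,a_n]$, and choose $p$ with $a_p\leq x\leq a_{p+1}$. This cut satisfies \eqref{eq:goodcut}.

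Put $\kappa=W/(2s)$. Since $\kappa\leq\kappa_0+\sigma$, all crossings of $p$ satisfy $w_{bcj}\geq\kappa j$.

Let $m=\dim Z_p$. The claim is clear for $m\leq0$, so let $m\geq1$. By Corollary \ref{cor:length}, $m<s$. The integer $k=\lfloor2m^2/(\pi^2s)\rfloor$ therefore satisfies $k\leq m$, and also $\kappa\geq\pi^2kW/(4m^2)$. Hence $n^3\geq4e^k$, by Proposition \ref{prop:chebyshev} if $k\geq1$, and trivially if $k=0$. It follows that
\[
m^2\ \leq\ \frac{\pi^2s}2\,(3\log n+1-\log4)\ \leq\ 14.81\,s\log n-1.9\,s .
\]
Adding $2m+1\leq2s$, and using $0.1\leq0.19\log2\leq0.19\log n$, we obtain the claim. \qed

\paragraph{C. Proof of Theorem \ref{thm:main}.}
Put $K=\sqrt{15}/(1-2^{-1/2})$, so that $K^2<175$. We prove by induction on $n$ that
\[
\dim Y+1\ \leq\ K\sqrt{s\log n}.
\]
We may assume that $Y$ is nonempty, and hence that $n\geq2$.

Take the cut $p$ of Proposition \ref{prop:cut}, and put $f=\dim Z_p+1$. By homogeneous prime avoidance, there are $f$ sections of positive powers of $L$ with no common zero on $Z_p$. Let $Y'\subset Y$ be their zero scheme. Then $\dim Y'+1\geq\dim Y+1-f$.

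On $Y'$ the families $D$ and $D'$ are exact, and hence so is $D''$. One of $D'$ and $D''$ has length at most $s/2$, and both have rank less than $n$. By the inductive hypothesis, $\dim Y'+1\leq K\sqrt{(s/2)\log n}$. Therefore
\[
\dim Y+1\ \leq\ \bigl(\sqrt{15}+2^{-1/2}K\bigr)\sqrt{s\log n}\ =\ K\sqrt{s\log n}.
\]
This completes the induction. \qed

\paragraph{D. Proof of Theorem \ref{thm:local}.}
Let $k$ be the integer part of the minimum in the statement. Note that $k\leq m$, since $\vartheta\leq1$. It is enough to show that $n^3\geq4e^k$, as $4e^k\geq e^{k+1}$. This is clear for $k=0$, so let $k\geq1$.

Put $\kappa=\pi^2kW/(4m^2)$. The two bounds on $k$ give
\[
2\kappa s_0\leq\frac{\pi^2}{30}\,\vartheta W\leq\frac{v-u}3,
\qquad
\kappa k\leq\frac{\pi^2}{36}\,\vartheta W\leq\frac{v-u}3 .
\]
Let $\Sigma$ consist of the numbers $a_i$ for the indices $i$ in condition (2). Apply Lemma \ref{lem:cover} with $J$ the middle third of $[u,v]$, and let $p=p(x)$ for the resulting point $x$.

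Let $(b,c,j)$ be a crossing of $p$, so that $a_c\leq x<a_b$. If $a_c$ and $a_b$ both lie in $[u,v]$, then
\[
w_{bcj}\geq a_b-a_c\geq\kappa(t_b-t_c)\geq\kappa j .
\]
Otherwise $w_{bcj}\geq(v-u)/3\geq\kappa k$. So Proposition \ref{prop:chebyshev} applies and gives $n^3\geq4e^k$. \qed


\section{Free complexes and torus actions}\label{sec:applications}

\paragraph{A. From modules to families.}
Let $R$ be a graded ring of dimension $d$, as in Theorem \ref{thm:algebra}.

\begin{lem}\label{lem:family}
Let $a_i$, $t_i$, $\sigma$ be as in Definition \ref{def:family}. Let $D$ be a square-zero $n\times n$ matrix with $D_{ij}\in R_{a_j-a_i+\sigma}$, such that $D_{ij}=0$ unless $t_i<t_j$ and $a_j-a_i+\sigma>0$. Suppose that the homology of $(R^n,D)$ has finite length. Then $D$ defines an exact weighted family, with the same weights and levels, on a projective scheme of dimension $d-1$.
\end{lem}

\pf The homology is graded, so it is supported at the ideal $R_+$. Localize at a prime not containing $R_+$, and let $e_1,\dots,e_n$ be the standard basis. We construct an operator $h$ with $Dh+hD=1$, one basis vector at a time. Suppose this has been done on the span of $e_1,\dots,e_{j-1}$, which contains $De_j$. Then $e_j-hDe_j$ is a cycle, hence a boundary, and we choose $he_j$ with $Dhe_j=e_j-hDe_j$. The existence of $h$ shows that $D$ stays exact over the residue field.

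Choose homogeneous generators $x_l$ of the $\kk$-algebra $R$, of positive degrees. Adjoin elements $\eta_l$ of degree $1$ subject to $\eta_l^{\deg x_l}=x_l$. The resulting ring $R'$ is generated in degree $1$ and is finite and free over $R$. Take $Y=\operatorname{Proj}R'$ and $L=\Oc(1)$. \qed

\vskip .2cm

\noindent{\sl Proof of Theorem \ref{thm:algebra}:}
Take a homogeneous basis of $\bigoplus F_i$, let the weights be the internal degrees, and put $\sigma=0$. By minimality, every nonzero entry of the differential has positive degree.

In case (a), order the basis by weight, and let the levels number the distinct weights. In case (b), order it first by homological degree and then by weight, and let the levels number the nonzero terms of $F$. The weights are then nondecreasing, by quasi-purity. In both cases Lemma \ref{lem:family} gives an exact family of length $s$ on a scheme of dimension $d-1$, and Theorem \ref{thm:main} applies. \qed

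\paragraph{B. Torus actions.}
Let $X$ be as in the Introduction, and let
\[
S=H^\bullet(BT,\QQ)=\QQ[x_1,\dots,x_r],\qquad\deg x_l=2.
\]
We use the minimal Hirsch--Brown model of the action \cite{AP}. It is an $S$-linear differential $D$ of degree $+1$ on $S\otimes_\QQ H^\bullet(X,\QQ)$, which vanishes modulo $(x_1,\dots,x_r)$ and whose cohomology is $H^\bullet_T(X,\QQ)$. As the stabilizers are finite, $H^\bullet_T(X,\QQ)=H^\bullet(X/T,\QQ)$ is finite-dimensional.

Choose a homogeneous basis of $H^\bullet(X,\QQ)$, of degrees
\[
0=a_1\leq\dots\leq a_n=N,\qquad n=b(X).
\]
The entry $D_{ij}$ has degree $a_j-a_i+1$. If it is nonzero, this degree is positive and even. So $a_j>a_i$, and $a_j-a_i$ is odd.

Define levels by $t_1=0$ and
\[
t_{i+1}-t_i=
\begin{cases}
1&\text{if $a_{i+1}-a_i$ is odd,}\\
0&\text{otherwise.}
\end{cases}
\]
Then $D_{ij}=0$ unless $t_i<t_j$. Moreover, $t_n-t_1$ is the number $s$ of sign changes in the sequence $((-1)^ib_i)$. By Lemma \ref{lem:family}, we obtain an exact family of rank $b(X)$ and length $s$, with $\sigma=1$, on a projective scheme $Y$ of dimension $r-1$.

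\vskip .2cm

\noindent{\sl Proof of Theorem \ref{thm:torus}:} Apply Theorem \ref{thm:main} to this family. \qed

\vskip .2cm

\noindent{\sl Proof of Theorem \ref{thm:torus-local}:}
We may assume $r\geq2$. For $x\in(u,v)$, the operator $D'$ of the cut $p(x)$ acts at each point on a space of dimension $\sum_{i\leq x}b_i$, and it interchanges the even and odd parts. By hypothesis these parts have different dimensions. So $D'$ is nowhere exact, and $Z_{p(x)}=Y$.

Thus conditions (1) and (2) of Theorem \ref{thm:local} hold with $m=r-1$. The width of the family is $W=N+s\leq2N$, so $\vartheta\geq\theta/2$. Since $9\sqrt2<13$, the claim follows. \qed


\end{document}
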